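\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Om}{O_{\max}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Condition number and overlaps of Ginibre eigenvectors]{The eigenvector condition number and the joint law of overlaps in the complex Ginibre ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The eigenvectors of a non-Hermitian random matrix are far from orthogonal. This is measured by their overlaps and by the condition number $\kappa$ of the eigenbasis. We first show that for the $N\times N$ complex Ginibre ensemble $\kappa$ is of order $N^{3/4}$, and that $\Prob(\kappa\le xN^{3/4})$ tends to $\exp(-4/(3x^4))$. The largest self-overlaps occur in pairs, and the pairs form a Poisson process. In the second part we compute the joint density of any number of eigenvalues and of all their diagonal and off-diagonal overlaps, at finite $N$ and in the bulk limit. The computation reduces to an average of a product of characteristic polynomials with a source of finite rank. This extends the law of a single self-overlap, found by Fyodorov and by Bourgade and Dubach, to the whole overlap matrix.
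\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the eigenvectors of the complex Ginibre ensemble \cite{Gin}, that is, of an $N\times N$ matrix $G$ with independent standard complex Gaussian entries. The eigenvalues of $G$ form a determinantal point process with a known kernel. The eigenvectors are described by the overlaps $O_{ij}$ of Chalker and Mehlig \cite{CM}. We determine the joint law of any finite block of the overlap matrix, the law of its largest diagonal entries, and the law of the condition number $\kappa(G)$ of the eigenbasis.

These quantities govern the stability of the spectrum. The number $\sqrt{O_{ii}}$ is the condition number of the $i$-th eigenvalue, and the $O_{ij}$ are the covariations of the eigenvalues when the matrix performs Brownian motion \cite{BD}. The number $\kappa(G)$ is the constant in the Bauer--Fike theorem and bounds the functional calculus of $G$ \cite{TE}. Its size for randomly perturbed matrices is central to approximate diagonalisation \cite{Davies,BKMS} and to the analysis of eigenvalue algorithms \cite{BGKS}.

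Chalker and Mehlig studied the means of $O_{11}$ and $O_{12}$. The law of a single self-overlap was found by Bourgade and Dubach \cite{BD} and by Fyodorov \cite{Fy}. Fyodorov's method passes through the average of a ratio of characteristic polynomials in a chiral ensemble with a source. Such averages were studied by Fyodorov, Grela and Strahov \cite{FGS}, and then in polynomial ensembles by Akemann, Strahov and W\"urfel \cite{ASW}, who name eigenvector statistics as one of their motivations. The law of a single self-overlap is now known to be universal \cite{Osman}. For several eigenvalues the exact results concern moments: second moments \cite{BD}, conditional means \cite{ATTZ}, and correlators at macroscopic distances \cite{CR}. See also the replica computation \cite{CXR}, and \cite{BD,BZ} for angles between right eigenvectors. To our knowledge neither the law of $O_{12}$ nor the joint law of $O_{11}$ and $O_{22}$ at microscopic distance has been computed.

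Less is known about $\kappa(G)$. The inequality $\kappa^2\le N\sum_iO_{ii}$ gives $\kappa(G)=O(N^{3/2})$, as in the work of Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS}; see \cite{EJ} for non-Gaussian entries. A typical overlap is of order $N$ \cite{BD,CEHS}, which gives a lower bound of order $N^{1/2}$. Bourgade and Dubach showed that the bulk self-overlaps do not exceed $N^{3/2+\varepsilon}$, but this does not control $\kappa(G)$, which depends on all eigenvectors together. We are not aware of an earlier determination of the exponent. We show that it is $3/4$ and find the limit law. The mechanism is that the unit eigenvectors form a matrix of norm $N^{o(1)}$, so that $\kappa(G)$ is decided by a single pair of nearly colliding eigenvalues. Such pairs live on the scale of the smallest gaps, whose Poisson statistics are due to Shi and Jiang \cite{SJ}.

Section \ref{S:2} contains the definitions and the results. Theorem \ref{ThmKappa} gives the law of $\kappa(G)$, and Theorem \ref{ThmPoisson} describes the largest overlaps. Theorems \ref{ThmFinite} and \ref{ThmBulk} give the joint density of eigenvalues and overlaps. The proofs occupy Sections \ref{S:3}--\ref{S:5}. In Section \ref{S:6} we evaluate the density for one and for two eigenvalues. Appendix \ref{App} collects estimates for the Ginibre process conditioned to contain given points.

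\section{Definitions and statement of results}\label{S:2}

\subsection{Eigenvectors in the Ginibre ensemble}
Let $G$ have independent complex Gaussian entries with mean zero and $\E|G_{ij}|^2=1$. Its eigenvalues $z_1,\dots,z_N$ are almost surely distinct. Let $V$ be the matrix whose columns $r_i$ are unit right eigenvectors, with independent uniform phases. The rows $l_i$ of $V^{-1}$ are left eigenvectors, and $P_i=r_il_i$ are the spectral projections. Norms of matrices are operator norms unless stated otherwise.

\begin{defn}
The \emph{overlaps} and the \emph{eigenvector condition number} are
\[
O_{ij}=(l_il_j^*)(r_j^*r_i),\qquad
\kappa(G)=\inf\bigl\{\|S\|\,\|S^{-1}\|:\ S^{-1}GS\text{ is diagonal}\bigr\}.
\]
We put $\Om=\max_iO_{ii}$. Note that $O_{ii}=\|l_i\|^2=\|P_i\|^2$.
\end{defn}

We use two classical facts, see \cite{Gin} and \cite[Chapter 6]{HKPV}. First, the eigenvalues have the density
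\begin{equation}\label{jpdf}
\frac{|\Delta_N(z_1,\dots,z_N)|^2\,e^{-\sum_j|z_j|^2}}{\pi^N\prod_{j=1}^Nj!},
\end{equation}
where $\Delta_N$ is the Vandermonde determinant. Their correlation functions are $\rho_k=\det[K_N(z_a,z_b)]_{a,b=1}^k$, with
\begin{equation}\label{kernel}
K_N(z,w)=\frac1\pi e^{-(|z|^2+|w|^2)/2}\sum_{j=0}^{N-1}\frac{(z\bar w)^j}{j!}.
\end{equation}
We write $K_\infty$ for the full series. Second, condition on the eigenvalues and list them in any order. Then $G$ is unitarily similar to an upper triangular matrix $T$ with this diagonal, and the $T_{ij}$, $i<j$, are independent standard complex Gaussians. We call $T$ the \emph{Schur form}.

For distinct points $\bw=(w_1,\dots,w_k)$, let $\Prob^{\bw}$ be the conditional law given that they are eigenvalues. The expectation of a sum over ordered $k$-tuples of distinct eigenvalues is obtained by integrating $\E^{\bw}$ against $\rho_k(\bw)$. We write $\gamma_n$ for a Gamma variable with density $x^{n-1}e^{-x}/(n-1)!$. The letter $C$ denotes constants independent of $N$, and \emph{with high probability} means with probability tending to one.

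\subsection{The condition number and the largest overlaps}
Our first main result is the following.

\begin{thm}\label{ThmKappa}
As $N\to\infty$ we have, in probability,
\[
\frac{\kappa(G)}{2\sqrt{\Om}}\to1,\qquad
\frac{\|V^{-1}\|}{\sqrt{2\Om}}\to1,\qquad
\frac{\log\|V\|}{\log N}\to0 .
\]
Moreover, for every $x>0$,
\begin{equation}\label{kappalaw}
\lim_{N\to\infty}\Prob\bigl(\kappa(G)\le xN^{3/4}\bigr)=\exp\Bigl(-\frac{4}{3x^4}\Bigr),
\end{equation}
and $\Prob(\|V^{-1}\|\le xN^{3/4})\to\exp(-1/(3x^4))$.
\end{thm}

The limit laws come from a description of all large overlaps.

\begin{thm}\label{ThmPoisson}
Let $\Pi$ be the Poisson process on $\{|\zeta|<1\}\times(0,\infty)$ with intensity
\[
\nu(d^2\zeta\,dx)=\frac{(1-|\zeta|^2)^2}{2\pi x^3}\,d^2\zeta\,dx .
\]
For every $x_0>0$, the restriction of
\[
\sum_{i=1}^N\delta_{(N^{-1/2}z_i,\;N^{-3/2}O_{ii})}
\]
to $\C\times(x_0,\infty)$ converges in law, as a finite measure, to the restriction of $2\Pi$. In particular,
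\begin{equation}\label{Omaxlaw}
\lim_{N\to\infty}\Prob\bigl(\Om\le xN^{3/2}\bigr)=\exp\Bigl(-\frac1{12x^2}\Bigr).
\end{equation}
\end{thm}

\begin{rem}
Every point of $\Pi$ is counted twice. Independent overlaps with the one-point law of \cite{BD,Fy} would give the constant $1/6$ in \eqref{Omaxlaw} instead of $1/12$.
\end{rem}

\subsection{The joint density of eigenvalues and overlaps}
To an ordered $k$-tuple of distinct eigenvalues, labelled $\bz=(z_1,\dots,z_k)$, we attach the Gram matrices
\[
\sR=(r_a^*r_b)_{a,b=1}^k,\qquad \sL=(l_al_b^*)_{a,b=1}^k .
\]
Then $O_{ab}=\sL_{ab}\sR_{ba}$. The matrix $\sR$ is positive definite with unit diagonal. We define $\mathcal P_N$ by
\[
\E\sum_{k\text{-tuples}}F(\bz,\sR,\sL)=\int F\,\mathcal P_N(\bz,\sR,\sL)\,
\prod_ad^2z_a\,d\sL_{aa}\prod_{a<b}d^2\sR_{ab}\,d^2\sL_{ab}
\]
for all measurable $F\ge0$. Put
\[
Z=\operatorname{diag}(z_1,\dots,z_k),\qquad \widehat Z=Z\oplus Z,\qquad W=\sR^{-1}\sL^{-1}.
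\]
For a $2k\times2k$ matrix $Q$ put
\begin{gather*}
\mathcal J(Q)=\det\begin{pmatrix}\widehat Z&-Q\\ Q^*&\widehat Z^*\end{pmatrix},\\
\mathcal M(Q)=\det\begin{pmatrix}\widehat Z\otimes1-1\otimes Z(1-W)&-Q\otimes\sR^{-1}\\
Q^*\otimes\sL^{-1}&\widehat Z^*\otimes1-1\otimes Z^*(1-W^*)\end{pmatrix}.
\end{gather*}

\begin{thm}\label{ThmFinite}
Let $N\ge2k$. The density $\mathcal P_N$ is carried by the set $\sL>\sR^{-1}$, where
\begin{equation}\label{PN}
\begin{split}
\mathcal P_N={}&\frac{|\Delta_k(\bz)|^4\,(\det W)^k\det(1-W)^{N-2k}}{\pi^{k^2}\prod_{a=1}^{2k}(N-a)!}\;
\E\bigl[\mathcal J(Q)^{N-2k}\mathcal M(Q)\bigr]\\
&\times\exp\bigl(-\Tr Z^*\sR Z\sR^{-1}-\Tr Z^*\sL^{-1}Z\sL+\Tr Z^*\sL^{-1}Z\sR^{-1}\bigr).
\end{split}
\end{equation}
The expectation is over a $2k\times2k$ Ginibre matrix $Q$.
\end{thm}

The dimension of the integral does not depend on $N$, and this allows us to pass to the limit.

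\begin{thm}\label{ThmBulk}
Fix $|\zeta|<1$ and distinct $y_1,\dots,y_k\in\C$. Put $z_a=\sqrt N\zeta+y_a$ and $\tau=N(1-|\zeta|^2)$. Under $\Prob^{\bz}$ the law of $(\sR,\sL/\tau)$ converges in total variation. The limit has the density $\mathcal P(\by,\sR,\sL)/\det[K_\infty(y_a,y_b)]$ on the set $\sR>0$, $\sL>0$, where
\begin{equation}\label{Pbulk}
\begin{split}
\mathcal P={}&\frac{|\Delta_k(\by)|^4\,
\exp\bigl(-\Tr Y^*\sR Y\sR^{-1}-\Tr Y^*\sL^{-1}Y\sL-\Tr(\sR\sL)^{-1}\bigr)}{\pi^{k^2}\det(\sR\sL)^k\,\prod_{j=0}^{2k-1}j!}\\
&\times\int_{U(2k)}e^{\Tr\widehat YU\widehat Y^*U^*}
\det\begin{pmatrix}\widehat Y\otimes1-1\otimes Y&-U\otimes\sR^{-1}\\
U^*\otimes\sL^{-1}&\widehat Y^*\otimes1-1\otimes Y^*\end{pmatrix}dU .
\end{split}
\end{equation}
Here $Y=\operatorname{diag}(y_1,\dots,y_k)$, $\widehat Y=Y\oplus Y$, and $dU$ is the Haar probability measure.
\end{thm}

For $k=2$ the group integral is elementary. Proposition \ref{PropTwo} gives the resulting joint law of $O_{11}$, $O_{22}$ and $O_{12}$.

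\begin{rem}
All our proofs use the Gaussian Schur form. We make no claim for real or non-Gaussian matrices, and we determine $\|V\|$ only up to a factor $N^{o(1)}$.
\end{rem}

\section{Proof of Theorem \ref{ThmPoisson}}\label{S:3}

We start from the recursion of \cite{CM}, in the form given in \cite{BD}.

\begin{lem}\label{LemProduct}
Condition on the eigenvalues, fix their order, and fix $p$. Then
\[
O_{pp}=\prod_{j\ne p}\Bigl(1+\frac{|g_{p,j}|^2}{|z_p-z_j|^2}\Bigr),
\]
where the $g_{p,j}$, $j\neq p$, are independent standard complex Gaussians. We have $g_{p,p-1}=T_{p-1,p}$. For $j>p$ the variable $g_{p,j}$ is a function of the first $j$ columns of $T$ and is independent of the first $j-1$ columns.
\end{lem}

\begin{proof}
Let $u$ and $v$ be the left and right eigenvectors of $T$ for $z_p$ with $u_p=v_p=1$. They vanish before and after the position $p$, respectively. Hence $uv=1$ and $O_{pp}=\|u\|^2\|v\|^2$. For $j>p$,
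\[
(z_p-z_j)u_j=\sum_{p\le i<j}u_iT_{ij}=:g_{p,j}\Bigl(\sum_{p\le i<j}|u_i|^2\Bigr)^{1/2}.
\]
Given the earlier columns, $g_{p,j}$ is a standard complex Gaussian. Including $u_j$ multiplies the squared norm by $1+|g_{p,j}|^2/|z_p-z_j|^2$. The same argument, applied to the rows $p-1,\dots,1$ of the first $p$ columns, treats $v$.
\end{proof}

The next two lemmas show that a large overlap requires a close neighbour, and that the neighbour has almost the same overlap.

\begin{lem}\label{LemNeighbour}
For $x>0$ and $0<\delta<1$, the expected number of eigenvalues with $O_{ii}>xN$ and with no other eigenvalue within distance $\delta$ is at most $CNx^{-5/2}\delta^{-1}$.
\end{lem}

\begin{proof}
Put $\varphi(u)=\E(1+|g|^2/|u|^2)^{5/2}-1$, with $g$ a standard complex Gaussian. Then
\[
\varphi(u)\le C|u|^{-5}\quad(|u|\le1),\qquad
\varphi(u)\le\tfrac52|u|^{-2}+C|u|^{-4}\quad(|u|\ge1).
\]
Condition on two eigenvalues $z,z'$ at distance $d\le1$, and let $O$ be the self-overlap of $z$. Suppose that $z'$ is the nearest neighbour of $z$. By Lemma \ref{LemProduct}, the expectation of $O^{5/2}$ given all eigenvalues is then at most
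\[
Cd^{-5}\prod_j\bigl(1+\varphi(z_j-z)\mathbf 1_{|z_j-z|\ge d}\bigr),
\]
where the product runs over the remaining eigenvalues. For $d\le|w-z|\le1$ their intensity at $w$ is at most $C|w-z|^4$, by \eqref{A:int}. The function $|u|^{-5}|u|^4$ is integrable near the origin. Therefore \eqref{A:prod} and \eqref{A:log} bound the expectation of the product by $\exp(\frac52\log N+C)$. By Markov's inequality,
\[
\Prob^{z,z'}(O>xN,\ z'\text{ is the nearest neighbour of }z)\le Cx^{-5/2}d^{-5}.
\]
We integrate this against $\rho_2(z,z')\le C\rho_1(z)d^2$ over $\delta<d\le1$ and obtain $CNx^{-5/2}\delta^{-1}$. For eigenvalues with no neighbour within distance $1$ we condition on $z$ alone. The same estimate then gives $CNx^{-5/2}$.
\end{proof}

\begin{lem}\label{LemTwin}
Fix $s_0>0$. With high probability, $|\sqrt{O_{ii}}-\sqrt{O_{jj}}|\le N^{5/8}$ for every pair with $\sqrt N|z_i-z_j|^2\le s_0$.
\end{lem}

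\begin{proof}
The difference is at most $\|P_i+P_j\|$. Condition on a pair $z,z'$ at distance at most $1$, and put it first in the Schur form. Let $T_0$ be the leading $2\times2$ block and $t$ its off-diagonal entry. The sum of the two projections has the nonzero rows $(1_2,x_3,\dots,x_N)$, where the $x_j\in\C^2$ solve
\[
(T_0-z_j)x_j=\binom{T_{1j}}{T_{2j}}+\sum_{3\le i<j}x_iT_{ij}.
\]
Given the earlier columns, the right side is a centred Gaussian vector with covariance $\Lambda_{j-1}=1+\sum_{3\le i<j}x_ix_i^*$. Thus, given $t$ and the eigenvalues,
\[
\E\Tr\Lambda_N\le2\prod_{j\ge3}\bigl(1+\varphi(z_j)\bigr),\qquad \varphi(w)=\|(T_0-w)^{-1}\|^2 .
\]
We have
\[
\varphi(w)\le\begin{cases}C(1+|t|^2)|w-z|^{-2}|w-z'|^{-2},&|w-z|\le2,\\
|w-z|^{-2}+C(1+|t|^2)|w-z|^{-3},&|w-z|>2.\end{cases}
\]
By \eqref{A:int}--\eqref{A:log}, $\E^{z,z'}[\Tr\Lambda_N\mid t]\le Ne^{C(1+|t|^2)}$. The squared norm of the sum of the projections is at most $\Tr\Lambda_N$. Hence this norm exceeds $N^{5/8}$ with a probability that tends to zero uniformly in $z,z'$. The expected number of pairs in question is bounded, by \eqref{A:forest}, and the lemma follows.
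\end{proof}

We now find the joint law of the overlaps of several close pairs.

\begin{lem}\label{LemPairs}
Fix distinct $\zeta_1,\dots,\zeta_m$ in the open unit disc and nonzero $\omega_1,\dots,\omega_m\in\C$. Put $w_a=\sqrt N\zeta_a$, $w_a'=w_a+N^{-1/4}\omega_a$ and $\bw=(w_1',w_1,\dots,w_m',w_m)$. Then
\[
N^{m/2}\rho_{2m}(\bw)\to\prod_{a=1}^m\frac{|\omega_a|^2}{\pi^2}.
\]
Under $\Prob^{\bw}$, the self-overlaps of $w_1,\dots,w_m$, divided by $N^{3/2}$, converge jointly in law to
\[
\frac{1-|\zeta_a|^2}{|\omega_a|^2}\;\frac{\gamma_1^{(a)}}{\gamma_3^{(a)}},\qquad a=1,\dots,m,
\]
where all the Gamma variables are independent.
\end{lem}

\begin{proof}
\textit{Step 1.} Fix $R\ge1$, and let $D_a$ be the disc of radius $R$ around $w_a$. On the union of these discs $K_N-K_\infty$ is exponentially small in $N$, by the Cauchy--Schwarz inequality and the Poisson tail bound. So is $K_\infty$ between different discs, since $|K_\infty(z,w)|=\pi^{-1}e^{-|z-w|^2/2}$. Hence the $2m\times2m$ matrix $[K_N]$ at the points $\bw$ is block diagonal up to exponentially small errors. Its blocks have the determinants $\pi^{-2}(1-e^{-|w_a-w_a'|^2})$. This gives the first claim, and shows that the inverse matrix is polynomially bounded.

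It follows from \eqref{A:palm} that the conditional kernel on $\bigcup_aD_a$ is also block diagonal up to exponentially small errors. Translations change $K_\infty$ only by a gauge factor. So the $a$-th block is, after centring at $w_a$, the kernel $K_\infty$ conditioned on the points $0$ and $N^{-1/4}\omega_a$. This converges uniformly to
\[
\frac1\pi e^{-(|u|^2+|v|^2)/2}\sum_{n\ge2}\frac{(u\bar v)^n}{n!}.
\]
The configurations in the discs therefore converge to independent copies of the process with this kernel. By Kostlan's theorem \cite{Kostlan}, \cite[Theorem 4.7.1]{HKPV}, the squared moduli of its points are distributed as independent variables $\gamma_3,\gamma_4,\dots$.

\textit{Step 2.} Put the points $\bw$ first in the Schur form, in the given order, and apply Lemma \ref{LemProduct} with $p=2a$. The partner $w_a'$ contributes the factor $1+\sqrt N|t_a|^2/|\omega_a|^2$, where $t_a=T_{2a-1,2a}$. The other points of $\bw$ contribute factors that tend to $1$ in probability. By Lemma \ref{LemFar}, the remaining eigenvalues outside $D_a$ contribute
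\[
N(1-|\zeta_a|^2)R^{-2}e^{\epsilon_a},\qquad \limsup_N\E^{\bw}|\epsilon_a|\le C/R .
\]
It remains to treat the eigenvalues inside $D_a$. The discs are disjoint, so each column $j>2m$ supplies at most one variable $g_{2a,j}$ with $z_j\in D_a$. By the last assertion of Lemma \ref{LemProduct}, these variables and $t_1,\dots,t_m$ are jointly independent, given the eigenvalues. By Step 1, the $m$ inner products converge jointly to independent copies of
\[
\Xi_R=\prod_{n\ge3:\ \gamma_n\le R^2}\bigl(1+E_n/\gamma_n\bigr),
\]
independent of the $t_a$. Here the $E_n$ are independent standard exponential variables.

\textit{Step 3.} Let $R\to\infty$, and put $M=\lfloor R^2\rfloor$. Since $\gamma_n/n\to1$ almost surely, replacing the index set in $\Xi_R$ by $3\le n\le M$ changes the product by a factor that tends to $1$ in probability. The variable $\gamma_n/(\gamma_n+E_n)$ has the law $\mathrm{Beta}(n,1)$, and the product of these over $3\le n\le M$ has the law $\mathrm{Beta}(3,M-2)$. Hence $\Xi_R/R^2$ converges in law to $1/\gamma_3$. (This computation is the one used in \cite{BD} for a single eigenvalue.) As $|t_a|^2$ has the law of $\gamma_1$, letting first $N\to\infty$ and then $R\to\infty$ proves the lemma.
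\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPoisson}]
Fix $s_0>0$. Call a pair of eigenvalues $(z,z')$ \emph{close} if $\re z<\re z'$ and $\sqrt N|z-z'|^2\le s_0$. Let $\eta_N$ have one point $(N^{-1/2}z,N^{-3/2}O)$ for each close pair, where $O$ is the self-overlap of $z$.

Consider the $m$-th factorial moment measure of $\eta_N$. By \eqref{A:forest}, the $m$-tuples of distinct close pairs in which two pairs share an eigenvalue contribute $o(1)$. For the other tuples we use the variables of Lemma \ref{LemPairs}. The Jacobian is $N^{m/2}$, and by \eqref{A:int}
\[
N^{m/2}\rho_{2m}(\bw)\le C^m\prod_a\rho_1(\sqrt N\zeta_a)|\omega_a|^2 .
\]
The function $\rho_1(\sqrt N\zeta)$ converges in $L^1$ to $\pi^{-1}\mathbf 1_{|\zeta|<1}$. By Lemma \ref{LemPairs} and dominated convergence, the factorial moment measure converges weakly to $\nu_{s_0}^{\otimes m}$. Writing $s=|\omega|^2$, the measure $\nu_{s_0}$ is the image of
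\[
\frac{s}{2\pi}\,\mathbf 1_{|\zeta|<1}\mathbf 1_{0<s\le s_0}\,d^2\zeta\,ds
\]
under the random map $(\zeta,s)\mapsto(\zeta,(1-|\zeta|^2)\gamma_1/(s\gamma_3))$, averaged over $\gamma_1,\gamma_3$. Thus $\eta_N$ converges to the Poisson process with intensity $\nu_{s_0}$.

As $s_0\to\infty$, the mass that $\nu_{s_0}$ gives to $d^2\zeta\times(x,\infty)$ increases to
\[
\frac{(1-|\zeta|^2)^2}{4\pi x^2}\,\E\gamma_1^2\;\E\gamma_3^{-2}\,d^2\zeta=\frac{(1-|\zeta|^2)^2}{4\pi x^2}\,d^2\zeta .
\]
So $\nu_{s_0}$ increases to $\nu$. By Lemma \ref{LemNeighbour}, outside an event of probability $Cx_0^{-5/2}s_0^{-1/2}$, every eigenvalue with $O_{ii}>x_0N^{3/2}$ belongs to a close pair. With high probability the close pairs are disjoint, by \eqref{A:forest}. By Lemma \ref{LemTwin}, the two members of each pair give points at distance $o(1)$. Letting $N\to\infty$ and then $s_0\to\infty$ proves the convergence to $2\Pi$. Finally, $\nu(\C\times(x,\infty))=1/(12x^2)$, which gives \eqref{Omaxlaw}.
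\end{proof}

\section{Proof of Theorem \ref{ThmKappa}}\label{S:4}

Put $\hat l_i=l_i/\|l_i\|$. The transposes of these rows are the unit right eigenvectors of $G^T$, which is a Ginibre matrix with the same eigenvalues. So every estimate for the $r_i$ below holds for the $\hat l_i$ as well. The $2\times2$ Schur block shows that, given the eigenvalues,
\begin{equation}\label{angle}
|r_i^*r_j|^2\quad\text{has the law of}\quad\frac{|t|^2}{|t|^2+|z_i-z_j|^2},
\end{equation}
where $t$ is a standard complex Gaussian, cf.\ \cite{BD}. Summing the resulting bounds on $|r_i^*r_j|$ would only give $\|V\|^2\le N^{1/2+o(1)}$. The following proposition uses the cancellation between the phases.

\begin{prop}\label{PropV}
For every $\eta\in(0,1)$, with high probability $\|V\|\le N^\eta$.
\end{prop}

\begin{proof}
\textit{Step 1.} Put $\ell=N^{\eta/4}$. By \eqref{A:prod}, the probability that some eigenvalue has more than $3\ell^2$ others within distance $\ell$ is at most $N\exp((e-1)\ell^2-3\ell^2)$. Outside this event a greedy colouring splits the spectrum into at most $4\ell^2$ classes, such that all distances within a class exceed $\ell$. We condition on the eigenvalues. Let $\Gamma$ be the Gram matrix $(r_i^*r_j)$ of one class. We claim that for every fixed $p$
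\begin{equation}\label{moment}
\E\Tr\Gamma^p\le C_pN .
\end{equation}
If so, then with high probability $\|\Gamma\|\le N^{2/p}$ for all classes. Since $\|V\|^2=\|\sum_ir_ir_i^*\|$ is at most the sum of these norms, the proposition follows by taking $p>2/\eta$.

\textit{Step 2.} Consider one term $\Gamma_{i_1i_2}\cdots\Gamma_{i_pi_1}$ of the trace, and let $I$ be the set of its indices. Put the eigenvalues from $I$ first in the Schur form, and relabel them $1,\dots,m$. The right eigenvector $v_b$ with $v_b(b)=1$ has the coordinates
\begin{equation}\label{paths}
v_b(a)=\sum_{a=a_0<a_1<\dots<a_n=b}\ \prod_{h=0}^{n-1}\frac{T_{a_ha_{h+1}}}{z_b-z_{a_h}},\qquad a\le b .
\end{equation}
We call each summand the weight of the path $a_0,\dots,a_n$. Our term equals
\[
\prod_{h=1}^p\frac{v_{i_h}^*v_{i_{h+1}}}{1+y_{i_h}},\qquad y_b=\sum_{a<b}|v_b(a)|^2,\quad i_{p+1}=i_1 .
\]
Every $L^q$ norm of $y_b$ is $O(\ell^{-2})$. Replace each $(1+y)^{-1}$ by $\sum_{j<D}(-y)^j$, which differs from it by at most $y^D$. This changes the expectation of the term by $O(\ell^{-2D})$. We fix $D$ so large that this error is $O(N^{-p})$. What is left is a sum of a bounded number of monomials. Each monomial is, up to sign, a product of path weights and of complex conjugates of path weights.

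\textit{Step 3.} Take a monomial with nonzero expectation. Each factor $v_b^*v_{b'}$ supplies two paths with a common starting point, ending at $b$ and $b'$. So the edges of all the paths together connect $I$. The law of each $T_{ac}$ is rotation invariant, so each edge occurs equally often in plain and in conjugated paths. Hence the plain paths alone connect $I$, and so do the conjugated paths.

By \eqref{paths}, the denominators of a path form a star on the vertex set of that path. Therefore the denominators of the plain paths contain a spanning tree $\mathcal T$ of $I$, and those of the conjugated paths contain a spanning tree $\mathcal T'$. All other denominators have modulus at least $1$. The expectation of the monomial is thus bounded by
\[
C\prod_{ab\in\mathcal T}\frac1{|z_a-z_b|}\prod_{ab\in\mathcal T'}\frac1{|z_a-z_b|}
\le C\prod_{ab\in\mathcal T}\frac1{|z_a-z_b|^2}+C\prod_{ab\in\mathcal T'}\frac1{|z_a-z_b|^2}.
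\]
A class consists of at most $N$ points at mutual distances above $\ell$. So within a class
\[
\max_a\sum_{b\ne a}|z_a-z_b|^{-2}\le C\ell^{-2}\log N\le1
\]
for large $N$. Summing over the vertices of a tree from the leaves to the root gives at most $N$. The number of trees, and of index sequences with a given $I$, is bounded in terms of $p$. This proves \eqref{moment}.
\end{proof}

Put $\varepsilon=1/100$ and $\mathcal S=\{i:O_{ii}>N^{3/2-\varepsilon}\}$.

\begin{lem}\label{LemSpecial}
With high probability, $\|\sum_{i\in\mathcal S}r_ir_i^*\|\le2+N^{-1/10}$.
\end{lem}

\begin{proof}
Put $\delta=N^{-1/4+3\varepsilon}$, and call two eigenvalues \emph{partners} if their distance is at most $\delta$. The following statements hold with high probability.
\begin{enumerate}
\item Every eigenvalue from $\mathcal S$ has a partner. By Lemma \ref{LemNeighbour} the expected number of exceptions is $O(N^{-\varepsilon/2})$.
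\item At most $N^{13\varepsilon}$ eigenvalues have a partner, and none has two. By \eqref{A:forest} the two expected counts are $O(N^{12\varepsilon})$ and $O(N\delta^8)$.
\item Disjoint pairs of partners are at distance at least $N^{1/4}$. By \eqref{A:int} the expected number of exceptions is $O(N\delta^4\cdot N^{1/2}\delta^4)=o(1)$.
\item For all $i\ne j$ we have $|r_i^*r_j|\le|z_i-z_j|^{-1}\log N$. This follows from \eqref{angle} and a union bound.
\end{enumerate}
Each row of the Gram matrix $(r_i^*r_j)_{i,j\in\mathcal S}$ then contains its diagonal entry and at most one entry from a partner. The moduli of its other entries sum to at most $N^{13\varepsilon-1/4}\log N\le N^{-1/10}$ for large $N$. The norm of a Hermitian matrix is at most its largest absolute row sum, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmKappa}]
The assertion on $\|V\|$ follows from Proposition \ref{PropV} and $\|V\|\ge1$. By \eqref{Omaxlaw}, $N^{-3/2}\Om$ is tight in $(0,\infty)$. Let $\theta\in\{1/2,1\}$. Splitting the sum according to $\mathcal S$, and using Proposition \ref{PropV} and Lemma \ref{LemSpecial}, we obtain
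\begin{equation}\label{split}
\begin{split}
\Bigl\|\sum_iO_{ii}^\theta\,r_ir_i^*\Bigr\|&\le N^{(3/2-\varepsilon)\theta}\|V\|^2+(2+N^{-1/10})\,\Om^\theta\\
&=(2+o(1))\,\Om^\theta,
\end{split}
\end{equation}
where $o(1)$ tends to zero in probability. The same bound holds with $\hat l_i^*\hat l_i$ in place of $r_ir_i^*$.

Take $S=V\operatorname{diag}(O_{ii}^{1/4})$. Its columns are $O_{ii}^{1/4}r_i$, and the rows of $S^{-1}$ are $O_{ii}^{1/4}\hat l_i$. By \eqref{split} with $\theta=1/2$,
\[
\kappa(G)\le\|S\|\,\|S^{-1}\|\le(2+o(1))\sqrt{\Om}.
\]
Conversely, if $S$ is any matrix that diagonalises $G$, then $S^{-1}(1-2P_i)S$ is diagonal with entries $\pm1$. Hence $\kappa(G)\ge\|1-2P_i\|\ge2\sqrt{O_{ii}}-1$ for every $i$. This proves the assertion on $\kappa(G)$.

The bound \eqref{split} with $\theta=1$ gives $\|V^{-1}\|^2\le(2+o(1))\Om$. Now let $i$ be the index with $O_{ii}=\Om$. By Lemma \ref{LemNeighbour}, there is a $j\neq i$ with $\sqrt N|z_i-z_j|^2\le s_0$, with a probability that is close to one for large $s_0$ and $N$. By Lemma \ref{LemTwin}, $O_{jj}=(1+o(1))O_{ii}$. By \eqref{angle}, $|\hat l_i\hat l_j^*|\to1$ for all such pairs, since their expected number is bounded. Therefore
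\[
\|V^{-1}\|^2\ge O_{ii}+O_{jj}|\hat l_i\hat l_j^*|^2=(2-o(1))\Om .
\]
The two limit laws now follow from \eqref{Omaxlaw}.
\end{proof}

\section{Proof of Theorems \ref{ThmFinite} and \ref{ThmBulk}}\label{S:5}

We need a duality for products of characteristic polynomials. Identities of this type are well known, see e.g.\ \cite{Grela}. We include the short proof.

\begin{lem}\label{LemDual}
Let $\Gamma$ and $Q$ be Ginibre matrices of sizes $n$ and $m$. Let $A$ and $\Sigma>0$ be fixed $n\times n$ matrices, and let $\widehat Z=\operatorname{diag}(\hat z_1,\dots,\hat z_m)$. Then
\[
\E\prod_{\alpha=1}^m\bigl|\det(\hat z_\alpha-A-\Sigma^{1/2}\Gamma)\bigr|^2
=\E\det\begin{pmatrix}\widehat Z\otimes1-1\otimes A&-Q\otimes\Sigma\\
Q^*\otimes1&\widehat Z^*\otimes1-1\otimes A^*\end{pmatrix}.
\]
\end{lem}

\begin{proof}
Write the determinants as Berezin integrals over vectors $\bar\psi_\alpha,\psi_\alpha$, and their conjugates as integrals over $\bar\chi_\beta,\chi_\beta$. The exponent contains $\Gamma$ through
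\[
-\sum_\alpha\bar\psi_\alpha\Sigma^{1/2}\Gamma\psi_\alpha-\sum_\beta\bar\chi_\beta\Gamma^*\Sigma^{1/2}\chi_\beta .
\]
Averaging the exponential gives $\exp(-\sum_{\alpha,\beta}(\bar\psi_\alpha\Sigma\chi_\beta)(\bar\chi_\beta\psi_\alpha))$. This is also the average of
\[
\exp\sum_{\alpha,\beta}\bigl(-Q_{\alpha\beta}\,\bar\psi_\alpha\Sigma\chi_\beta+\overline{Q_{\alpha\beta}}\,\bar\chi_\beta\psi_\alpha\bigr).
\]
The remaining Berezin integral is the block determinant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFinite}]
In \cite{Fy} the Laplace transform of the overlap is computed, which leads to a ratio of characteristic polynomials. We instead take the left eigenvectors as integration variables, which leads to a product.

\textit{Step 1.} Put $n=N-k$, and split the Vandermonde determinant in \eqref{jpdf} between the first $k$ and the last $n$ eigenvalues. The lower right block of the Schur form may be conjugated by a Haar unitary matrix without changing $\sR$, $\sL$, or the law of the upper right block. This gives
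\begin{equation}\label{partial}
\E\sum_{k\text{-tuples}}F=\int\frac{|\Delta_k(\bz)|^2e^{-\sum_a|z_a|^2}}{\pi^k\prod_{a=1}^k(N-a)!}\;
\E\Bigl[F\prod_{a=1}^k|\det(z_a-G')|^2\Bigr]\prod_ad^2z_a .
\end{equation}
On the right, $F$ is evaluated for the matrix $\left(\begin{smallmatrix}T&B\\0&G'\end{smallmatrix}\right)$. From now on $T$ is the $k\times k$ upper triangular block with diagonal $\bz$. Its entries above the diagonal, and all entries of $B$ and $G'$, are independent standard complex Gaussians.

\textit{Step 2.} Write $T=SZS^{-1}$, where $S$ is upper triangular with unit columns and positive diagonal. Then $\sR=S^*S$ and $\Tr T^*T=\Tr Z^*\sR Z\sR^{-1}$. The entries of $T$ above the diagonal correspond bijectively to $\sR$, and we compute the Jacobian column by column.

Let the subscript $b$ denote the leading $b\times b$ block, and let $(s,\sigma)$ be the last column of $S_b$. Then $\sigma^2=1-\|s\|^2=\det\sR_b/\det\sR_{b-1}$. Above the diagonal, the $b$-th columns of $T$ and $\sR$ are $(z_b-T_{b-1})s/\sigma$ and $S_{b-1}^*s$. The map $s\mapsto s/\sigma$ on $\C^{b-1}$ has the Jacobian $\sigma^{-2b}$. So the $b$-th column contributes
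\[
\prod_{a<b}|z_b-z_a|^2\;\frac{(\det\sR_{b-1})^{b-1}}{(\det\sR_b)^{b}} .
\]
The total Jacobian is $|\Delta_k(\bz)|^2(\det\sR)^{-k}$.

\textit{Step 3.} The left eigenvectors are the rows of $S^{-1}(1_k,X)$, where the $k\times n$ matrix $X$ solves $B=TX-XG'$. Hence
\[
\Lambda:=1+XX^*=S\sL S^* .
\]
The change from $B$ to $X$ has the Jacobian $\prod_a|\det(z_a-G')|^2$, so these determinants now appear to the fourth power. Put $\Sigma=(1+X^*X)^{-1}$ and $A=X^*\Lambda^{-1}TX$. With Hilbert--Schmidt norms, completing the square gives
\[
\|G'\|_2^2+\|TX-XG'\|_2^2=\|\Sigma^{-1/2}(G'-A)\|_2^2+\Tr T^*\Lambda^{-1}T(\Lambda-1).
\]
The last trace equals $\Tr Z^*\sL^{-1}Z\sL-\Tr Z^*\sL^{-1}Z\sR^{-1}$. Apart from the exponential of minus this trace, the integration over $G'$ produces
\begin{equation}\label{Dave}
(\det\Lambda)^{-n}\;\E\prod_{a=1}^k\bigl|\det(z_a-A-\Sigma^{1/2}\Gamma)\bigr|^4 .
\end{equation}

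\textit{Step 4.} Apply Lemma \ref{LemDual} with $m=2k$. For almost every $X$ the kernel of $X$ has dimension $N-2k$. On it $A=A^*=0$ and $\Sigma=1$, which gives the factor $\mathcal J(Q)^{N-2k}$. The range of $X^*$ is invariant too. In the basis of the columns of $X^*$, the operators $A$, $\Sigma$ and $A^*$ have the matrices
\[
\Lambda^{-1}T(\Lambda-1),\qquad \Lambda^{-1},\qquad T^*(1-\Lambda^{-1}).
\]
The conjugation $M\mapsto S^*M(S^*)^{-1}$ turns them into
\[
\sL^{-1}Z(\sL-\sR^{-1}),\qquad \sL^{-1}\sR^{-1},\qquad Z^*(1-W^*).
\]
Multiply the first block row by $1\otimes\sL$ from the left, and the first block column by $1\otimes\sL^{-1}$ from the right. The resulting determinant is $\mathcal M(Q)$. So the expectation in \eqref{Dave} equals $\E[\mathcal J(Q)^{N-2k}\mathcal M(Q)]$.

\textit{Step 5.} The integrand now depends on $X$ only through $\Lambda$. By the Wishart formula, the image of $\pi^{-kn}dX$ is
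\[
\frac{\det(\Lambda-1)^{n-k}\,d\Lambda}{\pi^{k(k-1)/2}\prod_{a=1}^k(n-a)!},\qquad\Lambda>1 .
\]
We have $d\Lambda=(\det\sR)^kd\sL$, which cancels the power of $\det\sR$ from Step 2. Since $\Lambda^{-1}$ is similar to $W$,
\[
\det(\Lambda-1)^{n-k}(\det\Lambda)^{-n}=\det(1-W)^{N-2k}(\det W)^k .
\]
The Gaussian density of $T$ contributes another $\pi^{-k(k-1)/2}$. Inserting all factors in \eqref{partial} gives \eqref{PN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBulk}]
Put $m=2k$ and $c=\sqrt N\zeta$, so that $Z=c+Y$ and $\tau=N-|c|^2$.

\textit{Step 1.} Let $p_N$ be polynomials of bounded degree in the entries of an $m\times m$ matrix and their conjugates, with coefficients converging to those of $p$. We claim that
\begin{equation}\label{saddle}
\frac{e^{-\Tr\widehat Z\widehat Z^*+\Tr\widehat Y\widehat Y^*}}{\prod_{a=1}^m(N-a)!}\,
\E\bigl[\mathcal J(Q)^{N-m}p_N(Q/\sqrt\tau)\bigr]
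\to\frac{\int e^{\Tr\widehat YU\widehat Y^*U^*}p(U)\,dU}{\prod_{j=0}^{m-1}j!}.
\end{equation}
Write $Q=(\Omega-|c|^2)^{1/2}U$, where $\Omega=|c|^2+QQ^*$ and $U$ is an independent Haar unitary matrix. Put
\[
\mathcal K=\begin{pmatrix}c&-Q\\Q^*&\bar c\end{pmatrix},\qquad
\mathcal Y=\begin{pmatrix}\widehat Y&0\\0&\widehat Y^*\end{pmatrix},\qquad
\Phi=\bar\zeta\,\widehat Y+\zeta\,U\widehat Y^*U^* .
\]
Then $\mathcal J(Q)=\det(\mathcal K+\mathcal Y)$, $\det\mathcal K=\det\Omega$ and $\mathcal K\mathcal K^*=\Omega\oplus U^*\Omega U$. We absorb $(\det\Omega)^{N-m}$ into the law of $\Omega$. The left side of \eqref{saddle} becomes
\begin{equation}\label{wishart}
\frac1{\prod_{j<m}j!}\,\E\Bigl[\mathbf 1_{\Omega>|c|^2}\,e^{-\sqrt N\Tr\Phi}\det(1+\mathcal K^{-1}\mathcal Y)^{N-m}\,p_N(Q/\sqrt\tau)\Bigr],
\end{equation}
where $\Omega$ is now an $m\times m$ complex Wishart matrix with $N$ degrees of freedom.

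Write $\Omega=N+\sqrt NH$. Then $H$ converges in law to a Gaussian Hermitian matrix with $\E e^{-\Tr H\Phi}=e^{\Tr\Phi^2/2}$ for fixed $\Phi$. For bounded $H$ we have $Q/\sqrt\tau\to U$, and
\begin{align*}
(N-m)\Tr\mathcal K^{-1}\mathcal Y&=(N-m)\sqrt N\Tr\Omega^{-1}\Phi=\sqrt N\Tr\Phi-\Tr H\Phi+o(1),\\
\tfrac12(N-m)\Tr(\mathcal K^{-1}\mathcal Y)^2&=\re\bigl(\bar\zeta^2\Tr\widehat Y^2\bigr)-(1-|\zeta|^2)\Tr\widehat YU\widehat Y^*U^*+o(1).
\end{align*}
The higher terms of the logarithm contribute $O(N^{-1/2})$. Since
\[
\tfrac12\Tr\Phi^2=\re\bigl(\bar\zeta^2\Tr\widehat Y^2\bigr)+|\zeta|^2\Tr\widehat YU\widehat Y^*U^*,
\]
the average over $H$ gives the right side of \eqref{saddle}.

To justify taking the limit under the expectation, first let $\|\Omega-N\|\le N/2$. The inequality $|\det(1+M)|\le\exp(\re\Tr M+\frac12\|M\|_2^2)$ bounds the integrand in \eqref{wishart} by $e^{C(1+\|H\|)}$. This is uniformly integrable, because $H$ has uniformly Gaussian tails in this range. On the complement we use the singular values of $\mathcal K$ and the inequality $(\sigma+y)^2\le(1+N^{-1/2})(\sigma^2+\sqrt Ny^2)$. They give
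\[
|\mathcal J(Q)|^{N-m}\le e^{C\sqrt N}\det(\Omega+C\sqrt N)^{N-m}.
\]
Shifting $\Omega$ by $C\sqrt N$ costs another factor $e^{O(\sqrt N)}$. The event $\|\Omega-N\|>N/3$ has Wishart probability exponentially small in $N$, also after inserting polynomial factors. So the complement is negligible, and \eqref{saddle} is proved.

\textit{Step 2.} Replace $\sL$ by $\tau\sL$ in \eqref{PN}. The Jacobian $\tau^{k^2}$ combines with $(\det W)^k$ to give $\det(\sR\sL)^{-k}$. The factor $\det(1-W)^{N-2k}$ and the last term of the exponent together tend to
\[
\exp\Bigl(-\frac{N-|c|^2}{\tau}\Tr(\sR\sL)^{-1}\Bigr)=\exp\bigl(-\Tr(\sR\sL)^{-1}\bigr).
\]
The first two terms of the exponent equal
\[
-\Tr\widehat Z\widehat Z^*+\Tr\widehat Y\widehat Y^*-\Tr Y^*\sR Y\sR^{-1}-\Tr Y^*\sL^{-1}Y\sL .
\]
In $\mathcal M(Q)$ we move a factor $\sqrt\tau$ from one off-diagonal block to the other. Since $ZW=O(N^{-1/2})$, we see that $\mathcal M(Q)=p_N(Q/\sqrt\tau)$, where $p_N$ converges to the determinant in \eqref{Pbulk}. By \eqref{saddle}, the rescaled density converges to $\mathcal P$, locally uniformly in $\sR>0$, $\sL>0$.

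\textit{Step 3.} It remains to exclude a loss of mass. Under $\Prob^{\bz}$ the law of $\sR$ depends only on the differences $y_a-y_b$. By transposition, the same is true for the Gram matrix of the $\hat l_a$. Each $O_{aa}/\tau$ is tight in $(0,\infty)$. Indeed, in Lemma \ref{LemProduct} the other points of $\bz$ contribute a tight factor. The logarithm of the contribution of the eigenvalues within distance $1$ is non-negative, with bounded expectation by \eqref{A:int}. The rest is covered by Lemma \ref{LemFar} with $R=1$. Thus $(\sR,\sL/\tau)$ is tight in the open set $\sR>0$, $\sL>0$. Since $\rho_k(\bz)\to\det[K_\infty(y_a,y_b)]$, the limit is a probability density, and Scheff\'e's lemma completes the proof.
\end{proof}

\section{Special cases}\label{S:6}

For $k=1$ we have $\sR=1$ and $\sL=O$, the self-overlap. Theorem \ref{ThmFinite} becomes
\[
\mathcal P_N=\frac{e^{-2|z|^2+|z|^2/O}\,(1-1/O)^{N-2}}{\pi\,(N-1)!\,(N-2)!\;O^3}\,
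\E\Bigl[\det\bigl(|z|^2+QQ^*\bigr)^{N-2}\det\Bigl(\frac{|z|^2}O+QQ^*\Bigr)\Bigr],
\]
with $Q$ of size $2\times2$. This is the density computed in \cite{Fy}. Theorem \ref{ThmBulk} gives $\mathcal P=\pi^{-1}O^{-3}e^{-1/O}$, which is the law $1/\gamma_2$ of \cite{BD,Fy}.

For $k=2$ we obtain the law of the off-diagonal overlap, jointly with the two self-overlaps.

\begin{prop}\label{PropTwo}
In Theorem \ref{ThmBulk} let $k=2$ and $s=|y_1-y_2|^2$. The limit law of $(O_{11},O_{22},O_{12})/\tau$ is carried by the set $o_{11},o_{22}>0$, $q:=|o_{12}|^2/(o_{11}o_{22})<1$. Its density with respect to $do_{11}\,do_{22}\,d^2o_{12}$ is
\[
\frac{s^2}{\pi(1-e^{-s})}\int_q^1\frac{\mu_0\mu_2-\mu_1^2}{D^6}\,
\exp\Bigl(-\frac s{1-\alpha}-\frac s{1-\beta}-\frac{o_{11}+o_{22}+2\re o_{12}}D\Bigr)\frac{d\alpha}\alpha .
\]
Here $\beta=q/\alpha$, $D=o_{11}o_{22}(1-\alpha)(1-\beta)$, $\mu_j=\int_0^1u^je^{su}f(u)\,du$, and
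\begin{align*}
f(u)={}&1+s\bigl[u(o_{11}+o_{22})-2(1-u)\re o_{12}\bigr]\\
&+s^2o_{11}o_{22}\bigl(u+(1-u)\alpha\bigr)\bigl(u+(1-u)\beta\bigr).
\end{align*}
\end{prop}

\begin{proof}
Formula \eqref{Pbulk} is invariant under translations of $\by$, so we take $y_2=-y_1$. Put $o_{ab}=\sL_{ab}\sR_{ba}$, $\alpha=|\sR_{12}|^2$ and $\beta=|\sL_{12}|^2/(\sL_{11}\sL_{22})$. Then
\begin{gather*}
\det(\sR\sL)=D,\qquad \Tr(\sR\sL)^{-1}=\frac{o_{11}+o_{22}+2\re o_{12}}D,\\
\Tr Y^*\sR Y\sR^{-1}=\frac s{1-\alpha}-\frac s2,\qquad \Tr Y^*\sL^{-1}Y\sL=\frac s{1-\beta}-\frac s2 .
\end{gather*}
The integrand in \eqref{Pbulk} does not change if $U$ is multiplied on either side by a unitary matrix commuting with $\widehat Y$. By the cosine--sine decomposition we may take $U=U_1\oplus U_2$, where $U_j$ is the plane rotation by an angle $\theta_j$. The variables $u_j=\cos^2\theta_j$ have the density $6(u_1-u_2)^2$ on $[0,1]^2$, and $\Tr\widehat YU\widehat Y^*U^*=s(u_1+u_2-1)$.

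The determinant splits into one factor for each $j$. Put $a=Y\otimes1-1\otimes Y$. The $j$-th factor is
\[
D^{-2}\det\bigl(1+(U_j^T\otimes\sR)\,a\,(U_j\otimes\sL)\,a^*\bigr).
\]
The diagonal matrix $a$ has only two nonzero entries, $\pm(y_1-y_2)$. Restricting to these two coordinates gives $D^{-2}\det(1+s\,M_{\sR}M_{\sL})$, where
\[
M_{\sR}=\begin{pmatrix}\sR_{22}\cos\theta_j&\sR_{21}\sin\theta_j\\-\sR_{12}\sin\theta_j&\sR_{11}\cos\theta_j\end{pmatrix}
\]
and $M_{\sL}$ is formed in the same way from $\sL$. This equals $D^{-2}f(u_j)$. Andr\'eief's formula turns the integral over $u_1,u_2$ into $12(\mu_0\mu_2-\mu_1^2)$, so that
\[
\mathcal P=\frac{s^2(\mu_0\mu_2-\mu_1^2)}{\pi^4D^6}\exp\Bigl(-\frac s{1-\alpha}-\frac s{1-\beta}-\Tr(\sR\sL)^{-1}\Bigr).
\]
After integration over the phase of $\sR_{12}$, the measure $d^2\sR_{12}\,d^2\sL_{12}$ becomes $\pi\alpha^{-1}d\alpha\,d^2o_{12}$. Dividing by $\det[K_\infty(y_a,y_b)]=\pi^{-2}(1-e^{-s})$ gives the result.
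\end{proof}

\appendix
\section{Properties of the conditioned Ginibre process}\label{App}

Here we collect the estimates for the measures $\Prob^{\bw}$ that were used above. Sums and products over $j$ run over the $N-k$ eigenvalues other than $w_1,\dots,w_k$.

By \eqref{jpdf}, these eigenvalues form the orthogonal polynomial ensemble with the weight $e^{-|w|^2}\prod_a|w-w_a|^2$. So they are determinantal. As kernel we may take the orthogonal projection in $L^2(\C)$ onto the functions $p(w)e^{-|w|^2/2}$ with $\deg p<N$ and $p(w_a)=0$ for all $a$. It equals
\begin{equation}\label{A:palm}
K_N(u,v)-\sum_{a,b=1}^kK_N(u,w_a)\,(\mathbf K^{-1})_{ab}\,K_N(w_b,v),\qquad\mathbf K=[K_N(w_a,w_b)].
\end{equation}
We denote its diagonal by $\rho^{\bw}$. This function has total mass $N-k$, and $\rho_{k+1}(\bw,w)=\rho_k(\bw)\rho^{\bw}(w)$.

\begin{lem}\label{LemPalm}
For all distinct $w_1,\dots,w_k$, all $z\in\C$ and all measurable $\varphi\ge0$,
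\begin{gather}
\rho^{\bw}(w)\le\rho_1(w)\le\frac1\pi,\qquad \rho^{\bw}(w)\le\frac{e^4}\pi\prod_{a=1}^k\min(1,|w-w_a|^2),\label{A:int}\\
\E^{\bw}\prod_j\bigl(1+\varphi(z_j)\bigr)\le e^{\int\varphi\rho^{\bw}},\qquad
\operatorname{Var}^{\bw}\sum_j\varphi(z_j)\le\int\varphi^2\rho^{\bw},\label{A:prod}\\
\int_{|w-z|\ge1}\frac{\rho^{\bw}(w)}{|w-z|^2}\,d^2w\le\log N+1.\label{A:log}
\end{gather}
Further, fix a forest with $v$ vertices and $b$ components. The expected number of $v$-tuples of distinct eigenvalues in which all edges of the forest have length at most $\delta$ is at most
\begin{equation}\label{A:forest}
C_v\,N^b\,\delta^{4(v-b)} .
\end{equation}
\end{lem}

\begin{proof}
The number $\rho^{\bw}(w)$ is the supremum of $|p(w)|^2e^{-|w|^2}$ over the unit vectors in the range of the projection. This gives the first part of \eqref{A:int}. For such a $p$ put $f(u)=\sqrt\pi\,p(w+u)e^{-\bar wu-|w|^2/2}$. Then $\int|f|^2e^{-|u|^2}d^2u=\pi$, and hence $|f(u)|\le e^{|u|^2/2}$. The function $f$ vanishes at the points $w_a-w$. Dividing by the Blaschke factors of the disc $|u|<2$, we get $|f(0)|\le e^2\prod_a\min(1,|w-w_a|)$. This is the second part.

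By Hadamard's inequality, the correlation functions of the conditioned process are bounded by products of $\rho^{\bw}$. This gives both parts of \eqref{A:prod}. For \eqref{A:log} use $\rho^{\bw}\le1/\pi$ where $|w-z|\le\sqrt N$, and the total mass elsewhere. For \eqref{A:forest} add the points one at a time, each after its parent in the forest. A root contributes $N$. Every other vertex contributes $C\delta^4$, by \eqref{A:int}.
\end{proof}

\begin{lem}\label{LemFar}
Fix $k$, $R\ge1$ and $|\zeta|<1$, and let $z=\sqrt N\zeta+O(1)$. Let the $g_j$ be standard complex Gaussians, independent of each other and of the eigenvalues. Then, uniformly in $\bw$,
\[
\limsup_{N\to\infty}\E^{\bw}\Bigl|\sum_{|z_j-z|>R}\log\Bigl(1+\frac{|g_j|^2}{|z_j-z|^2}\Bigr)-\log\frac{N-|z|^2}{R^2}\Bigr|\le\frac{C_k}R .
\]
\end{lem}

\begin{proof}
Put $\varphi(w)=|w-z|^{-2}\mathbf 1_{|w-z|>R}$, so that $\int\varphi^2\rho^{\bw}\le R^{-2}$. Since $|\log(1+x)-x|\le x^2$ for $x\geq0$, the sum differs from $\sum_j|g_j|^2\varphi(z_j)$ by $O(R^{-2})$ in $L^1$. By independence and \eqref{A:prod}, the latter sum differs from $\int\varphi\rho^{\bw}$ by $O(R^{-1})$ in $L^2$. The function $\rho_1-\rho^{\bw}$ is non-negative with mass $k$. So replacing $\rho^{\bw}$ by $\rho_1$ costs at most $kR^{-2}$.

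The difference $\rho_1-\pi^{-1}\mathbf 1_{|w|<\sqrt N}$ has $L^1$ norm $o(N)$. It is exponentially small within distance $(1-|\zeta|)\sqrt N/2$ of $z$, and $\varphi=O(1/N)$ elsewhere. So it contributes $o(1)$. Finally, let $r(\theta)$ be the distance from $z$ to the circle $|w|=\sqrt N$ in the direction $\theta$. By the intersecting chords theorem $r(\theta)r(\theta+\pi)=N-|z|^2$. Therefore, for large $N$,
\[
\frac1\pi\int_{|w|<\sqrt N}\varphi(w)\,d^2w=\frac1\pi\int_0^{2\pi}\log\frac{r(\theta)}R\,d\theta=\log\frac{N-|z|^2}{R^2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASW} G. Akemann, E. Strahov and T. R. W\"urfel, \emph{Averages of products and ratios of characteristic polynomials in polynomial ensembles}, Ann. Henri Poincar\'e 21 (2020).

\bibitem{ATTZ} G. Akemann, R. Tribe, A. Tsareas and O. Zaboronski, \emph{On the determinantal structure of conditional overlaps for the complex Ginibre ensemble}, Random Matrices Theory Appl. 9 (2020).

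\bibitem{BGKS} J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava, \emph{Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time}, Found. Comput. Math. 23 (2023).

\bibitem{BKMS} J. Banks, A. Kulkarni, S. Mukherjee and N. Srivastava, \emph{Gaussian regularization of the pseudospectrum and Davies' conjecture}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{BZ} F. Benaych-Georges and O. Zeitouni, \emph{Eigenvectors of non normal random matrices}, Electron. Commun. Probab. 23 (2018).

\bibitem{BD} P. Bourgade and G. Dubach, \emph{The distribution of overlaps between eigenvectors of Ginibre matrices}, Probab. Theory Related Fields 177 (2020).

\bibitem{CM} J. T. Chalker and B. Mehlig, \emph{Eigenvector statistics in non-Hermitian random matrix ensembles}, Phys. Rev. Lett. 81 (1998).

\bibitem{CXR} Z. Chen, Z. Xiao and S. Ryu, \emph{Universal eigenvector statistics of non-Hermitian random matrices}, arXiv:2609.22079.

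\bibitem{CEHS} G. Cipolloni, L. Erd\H{o}s, J. Henheik and D. Schr\"oder, \emph{Optimal lower bound on eigenvector overlaps for non-Hermitian random matrices}, J. Funct. Anal. 287 (2024).

\bibitem{CR} N. Crawford and R. Rosenthal, \emph{Eigenvector correlations in the complex Ginibre ensemble}, Ann. Appl. Probab. 32 (2022).

\bibitem{Davies} E. B. Davies, \emph{Approximate diagonalization}, SIAM J. Matrix Anal. Appl. 29 (2007).

\bibitem{EJ} L. Erd\H{o}s and H. C. Ji, \emph{Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Fy} Y. V. Fyodorov, \emph{On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry}, Comm. Math. Phys. 363 (2018).

\bibitem{FGS} Y. V. Fyodorov, J. Grela and E. Strahov, \emph{On characteristic polynomials for a generalized chiral random matrix ensemble with a source}, J. Phys. A 51 (2018).

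\bibitem{Gin} J. Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. 6 (1965).

\bibitem{Grela} J. Grela, \emph{Diffusion method in random matrix theory}, J. Phys. A 49 (2016).

\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Zeros of Gaussian analytic functions and determinantal point processes}, Amer. Math. Soc., 2009.

\bibitem{Kostlan} E. Kostlan, \emph{On the spectra of Gaussian matrices}, Linear Algebra Appl. 162--164 (1992).

\bibitem{Osman} M. Osman, \emph{Universality for diagonal eigenvector overlaps of non-Hermitian random matrices}, preprint (2024).

\bibitem{SJ} D. Shi and Y. Jiang, \emph{Smallest gaps between eigenvalues of random matrices with complex Ginibre, Wishart and universal unitary ensembles}, preprint (2012).

\bibitem{TE} L. N. Trefethen and M. Embree, \emph{Spectra and pseudospectra}, Princeton Univ. Press, 2005.

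\end{thebibliography}
\end{document}
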